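\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}{\mathrm{av}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\title[Long-range time-periodic three-body scattering]{Long-range three-body scattering for Schr\"odinger equations with time-periodic potentials in $\mathbb R^d$, $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81U10; 35Q41; 35P25}
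\keywords{Asymptotic completeness; Three-body problem; Long-range potentials; Time-periodic Hamiltonians.}

\begin{document}

\begin{abstract}
We prove asymptotic completeness for three quantum particles in $\R^d$, $d\ge2$, whose pair potentials are periodic in time, smooth in space, and decay like $|x|^{-\mu}$ with $\mu>\sqrt3-1$. This is the range of the theorems of Enss and Derezi\'nski for static potentials, and it contains Coulomb tails. Nothing is assumed about the size or sign of the potentials, or about the spectra of the pairs. Since energy is not conserved, the main task is to exclude an infinite sequence of collisions at increasing speeds. We show that the wave emitted by a pair is too spread out in angle to be aimed at the third particle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the Schr\"odinger equation for three particles in $\R^d$, $d\ge2$, with an interaction that is periodic in time:
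\begin{equation}\label{eq}
i\partial_t\psi=H(t)\psi,\qquad H(t)=\tfrac12p^2+V(t,x),\qquad V(t,x)=\sum_{a\in\mathcal A}V_a(t,x^a).
\end{equation}
The centre of mass has been removed and the masses scaled out. Thus $x\in X=\R^{2d}$, $p=-i\nabla$, and $\mathcal A$ is the set of the three pairs. Each pair $a$ has orthogonal Jacobi coordinates $x=(x^a,x_a)\in X^a\oplus X_a=\R^d\oplus\R^d$, where $x^a$ is the relative position inside the pair. For $b\ne a$,
\begin{equation}\label{jacobi}
x^b=c_{ab}\,x^a+\sigma_{ab}\,x_a,\qquad c_{ab}^2+\sigma_{ab}^2=1,\qquad \sigma_0:=\min_{a\ne b}|\sigma_{ab}|>0 .
\end{equation}
Only \eqref{jacobi} will be used, so one of the masses may be infinite.

\medskip
\noindent\textbf{Assumptions on the potentials.} Each $V_a$ is real, and $V_a(t+1,\cdot)=V_a(t,\cdot)$. It is continuous in $(t,x^a)$ together with all its spatial derivatives, and for some $\mu>\sqrt3-1$,
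\begin{equation}\label{V}
|\partial^\alpha_{x^a} V_a(t,x^a)|\le C_\alpha\la x^a\ra^{-\mu-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
Decreasing $\mu$ if necessary, we suppose throughout that $\mu\le3/4$.
\medskip

Our aim is to describe all solutions of \eqref{eq} for large times. Let $U(t,s)$ be the propagator of $H(t)$, and $U^a(t,s)$ that of $\frac12(p^a)^2+V_a$ on $L^2(X^a)$. Let $\HH_{pp}$ and $\HH^a_{pp}$ be the closed spans of the eigenvectors of $U(1,0)$ and $U^a(1,0)$. Put $I_a=V-V_a$ and $H_a=H-I_a$. The comparison dynamics, modified as in Dollard \cite{Do}, are
\begin{align*}
D_0(t)&=\exp\Big(-i\int_0^t\big(\tfrac12p^2+V(\tau,\tau p)\big)d\tau\Big)&&\text{on }\HH_0=L^2(X),\\
D_a(t)&=U^a(t,0)\otimes\exp\Big(-i\int_0^t\big(\tfrac12p_a^2+I_a(\tau,\tau p_a)\big)d\tau\Big)&&\text{on }\HH_a=\HH^a_{pp}\otimes L^2(X_a).
\end{align*}

\begin{thm}\label{main}
Let $d\ge2$ and let the potentials satisfy the assumptions above. For $a\in\{0\}\cup\mathcal A$ the wave operators
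\[
W_af=\lim_{t\to+\infty}U(0,t)D_a(t)f,\qquad f\in\HH_a,
\]
exist, and there is an orthogonal decomposition
\[
L^2(X)=\HH_{pp}\oplus\Ran W_0\oplus\bigoplus_{a\in\mathcal A}\Ran W_a .
\]
\end{thm}

\begin{rem}
The same holds for $t\to-\infty$, by time reversal. The theorem also covers static potentials in a continuous periodic electric field $\mathcal E(t)$ of mean zero, that is, the Hamiltonian $\frac12p^2-\mathcal E(t)\cdot x+\sum V_a(x^a)$. Indeed, let $c(t)$ be a periodic solution of $\ddot c=\mathcal E$. The substitution $\psi=e^{i\dot c\cdot x-\frac i2\int_0^t|\dot c|^2}\tilde\psi(t,x-c)$ gives \eqref{eq} with the potentials $V_a(x^a+c^a(t))$. Softened Coulomb potentials $e_a\la x^a\ra^{-1}$ with arbitrary $e_a\in\R$ are allowed, in the plane and in space. We do not treat local singularities, particles on a line, or more than three particles.
\end{rem}

Theorem \ref{main} follows from Theorems \ref{thm-before} and \ref{thm-after} of Section \ref{sec2}. The plan resembles that in the work of Deng, Soffer and Yao \cite{DSY} on a soliton scattered by a potential. They follow the solution by an energy method until its constituents move apart. They then restart the equation and use a channel decomposition, with estimates that are uniform in the scale of the separation. In our setting the two steps are as follows.

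(i) A virial estimate shows that, at most times $s$ on a logarithmic scale, the particles or clusters recede from one another. The part of the solution that has travelled a distance of order $s$ is cut into $O(\log s)$ outgoing pieces. A solution with no such part is shown to lie in $\HH_{pp}$.

(ii) We restart the equation at time $s$ from each piece, and show that the piece lies within $O(s^{-\delta})$ of the scattering channels.

The difficulty is in step (ii). A pair may stay together for a very long time, absorb energy, and break up at high speed. One fragment may then hit the third particle and form a new long-lived pair, and the process may repeat. No conservation law forbids this, and the energy cut-offs on which the static theory rests are not available.

As in \cite{DSY}, and earlier in Rodnianski, Schlag and Soffer \cite{RSS}, we treat the two ranges of momenta separately. Low momenta cannot leave their channel, and high momenta are controlled by local smoothing. Here, however, the fast part is not small. We therefore apply local smoothing to its \emph{angular derivatives}, and deduce that most of it misses the third particle.

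To state the estimates, let $\mathcal B\subset\mathcal A$ and consider, for $t\ge1$,
\begin{equation}\label{K}
K(t)=\tfrac12p^2+\sum_{b\in\mathcal B}V_b(t,x^b)+E(t,x),\qquad |\partial_x^\alpha E|\le C_\alpha t^{-\mu-|\alpha|},
\end{equation}
where $E$ is real and continuous together with its $x$-derivatives. We call $\phi$ \emph{tame at time $s$} if
\[
\|(x/s)^\alpha p^\beta\phi\|\le C_{\alpha,\beta,\epsilon}\,s^\epsilon\qquad\text{for all }\alpha,\beta\text{ and all }\epsilon>0 .
\]
This is a condition on families of vectors: the constants must not depend on $s$ or on the member of the family. Fix a smooth radial function $0\le\chi\le1$ which equals $1$ on the unit ball and vanishes outside the ball of radius $2$.

\begin{thm}\label{thm-key}
Let $\phi$ be tame at time $s\ge1$, with $\|\phi\|\le1$. Let $i\partial_tu=K(t)u$ and $u(s)=\phi$.

{\rm(a)} For all $t\ge s$, $u(t)$ is tame at time $t$.

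{\rm(b)} Let $\mathcal B=\{a\}$, and suppose also that $|\partial_x^\alpha E|\le C_\alpha\la x^a\ra^{-\mu-|\alpha|}$. Let $v\ge v_0>0$ and $\ell>0$. Assume that either $\supp\hat\phi\subset\{|\xi^a|\le v\}$ or $\supp\phi\subset\{|x^a|\le\ell\}$. If $L$ is the generator of the rotations of $x^a$ in some two-dimensional plane, then
\[
\big\|L\big(1-\chi(p^a/2v)\big)u(t)\big\|\le C_\epsilon\, t^{1-\mu+\epsilon}\qquad(t\ge s,\ \epsilon>0).
\]
The constants in {\rm(a)} and {\rm(b)} depend only on the constants in the hypotheses, including $v_0$ and $\ell$. They do not depend on $s$ or $v$.
\end{thm}

By (b), the emitted wave cannot concentrate in an angle much smaller than $t^{-(1-\mu)}$. On the other hand, if a fragment misses the third particle by an angle $t^{-\gamma}$ with $\gamma<\mu/(2+\mu)$, the long-range force is too weak to pull it in. So we need
\begin{equation}\label{gamma}
1-\mu<\gamma<\frac{\mu}{2+\mu},
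\end{equation}
and such a $\gamma$ exists exactly when $\mu>\sqrt3-1$. The same inequality governs the size of a weakly bound pair in the static theory.

Several of our tools are borrowed. The convex function in Section \ref{sec3} is due to Graf \cite{Gr}, and we smooth it as in \cite{DG}. The splitting into incoming and outgoing parts, and the comparison argument of Section \ref{sec-pair}, adapt ideas of Enss \cite{En} and Derezi\'nski \cite{De}. Bounds of the form $t^\epsilon$ on Sobolev norms were obtained by Bourgain \cite{Bo} for one localized time-dependent potential. Angular regularity as an obstruction to focusing is familiar from diffraction on cones; see Melrose and Wunsch \cite{MW}.

We end with the history of the problem. For static short-range potentials, $N$-body completeness was proved by Sigal and Soffer \cite{SS}, and later by Graf \cite{Gr} and Yafaev \cite{Yaf}. The range $\mu>\sqrt3-1$ was reached by Enss \cite{En} for three particles and by Derezi\'nski \cite{De} in general. For time-periodic potentials, the two-body problem was solved by Yajima \cite{Ya} and Howland \cite{Ho}, and in the long-range case by Kitada and Yajima \cite{KY,YK}. Korotyaev \cite{Ko} and Nakamura \cite{Na} treated three particles by Faddeev's method, for very short-range potentials. M{\o}ller and Skibsted \cite{MS} developed the spectral theory of periodic $N$-body systems. Adachi \cite{Ad2} proved Mourre and minimal velocity estimates for $N=3$. Electric fields of non-zero mean lead to a different problem, studied in \cite{Ad1}. For small time-dependent potentials, Yajima \cite{Ya2} showed that Sobolev norms stay bounded.

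The closest work is that of Skibsted \cite{Sk}. For periodic short-range $N$-body systems he constructs the channel wave operators and identifies the span of their ranges with a finite energy subspace. Both \cite{Ad2} and \cite{Sk} record completeness as open for $N=3$, already in the short-range case. Some of the papers above allow less regular potentials than \eqref{V}. We know of no earlier completeness theorem for \eqref{eq} with general long-range periodic potentials.

\section{The analysis of three-body interactions}\label{sec2}

\subsection{Some phase space notation}
We write $y=x/t$ and $\mathbf D_0=\partial_t+i[\frac12p^2,\,\cdot\,]$. The symbol $O(t^{-k+})$ means $O(t^{-k+\epsilon})$ for every $\epsilon>0$, and $O(t^{-\infty})$ means $O(t^{-n})$ for every $n$. Two functions of $t$ are \emph{asymptotic} if their difference tends to $0$ in $L^2$. All propagators below preserve the Schwartz class, which justifies the commutator computations. We fix $\gamma$ as in \eqref{gamma} and put
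\[
\theta=\theta(t)=t^{-\gamma},\qquad \kappa=\mu-\gamma(2+\mu),\qquad \delta=\tfrac15(\gamma+\mu-1).
\]
Then $\frac14<\gamma<\frac3{11}$, $0<\kappa<\frac1{10}$ and $0<\delta<\frac1{100}$. For scalar or vector valued functions of time we use the seminorm
\[
\|f\|_{\av}^2=\limsup_{T\to\infty}\frac1{\log T}\int_1^T\|f(t)\|^2\,\frac{dt}t .
\]

A \emph{packet} at time $t$, centred at $z=(q,\xi)\in X\times X$, is a function
\[
t^{-d/2}e^{i\xi\cdot x}\,\omega\big((x-tq)/\sqrt t\,\big),
\]
where $\omega$ belongs to a bounded subset of the Schwartz space. Let $g_z$ be the packet built from one fixed radial $\omega$ with $\|\omega\|=1$ and $\hat\omega$ supported in the unit ball. The transform
\[
\T f(z)=(t/2\pi)^d\la g_z,f\ra
\]
is an isometry from $L^2(X)$ into $L^2(dz)$, and $\T^*F=(t/2\pi)^d\int F(z)g_z\,dz$. We write $\T_a$ for the analogous transform in the variable $x_a$ alone.

The operators $\T y-q\T$ and $\T p-\xi\T$ are $t^{-1/2}$ times transforms with other Schwartz windows. In particular
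\begin{equation}\label{T1}
\|\T y-q\T\|+\|\T p-\xi\T\|\le Ct^{-1/2}.
\end{equation}
By iteration, $F=\T f$ satisfies $\|\la z\ra^kF\|=O(t^{0+})$ for all $k$ when $f$ is tame. Conversely, these bounds on any $F$ make $\T^*F$ tame.

Let $\mathsf A(y,p)$ be a commuting tuple of real affine forms with bounded linear parts. Let $F$ be a constant plus a $C_c^\infty$ function. Writing $F$ as a Fourier integral and using \eqref{T1} in Duhamel's formula, we get
\begin{equation}\label{T2}
\big\|\T F(\mathsf A(y,p)/\rho)-F(\mathsf A(q,\xi)/\rho)\,\T\big\|\le C\rho^{-1}t^{-1/2}\qquad(\rho>0).
\end{equation}
The same facts hold for $\T_a$.

We call $z$ \emph{safe for $b$} at time $t$ if
\[
|(1-\lambda)q^b+\lambda\xi^b|\ge\theta(t)\qquad\text{for }0\le\lambda\le1 .
\]
We call $z$ \emph{outgoing for $a$} if $q^a\cdot\xi^a\ge\frac12|q^a|^2$. Taking the inner product with $q^a$ shows that, for $0\le\lambda\le1$,
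\begin{equation}\label{dich}
|(1-\lambda)q^a+\lambda\xi^a|\ge\tfrac12|q^a|\ \text{ if $z$ is outgoing},\qquad
|q^a-\lambda\xi^a|\ge\tfrac12|q^a|\ \text{ otherwise}.
\end{equation}

\subsection{Interactions up to a large time $s$}

\begin{defi}\label{def}
A \emph{safe state} at time $s$ is a vector $\T^*F$, where $\|F\|\le1$ and $F$ is supported on points $|z|\le s$ that are safe for all three pairs.

A \emph{pair state} at time $s$ is a tame vector $\phi$ with $\|\phi\|\le1$ and the following property. There are $a\in\mathcal A$ and $w\in X_a$ such that $v:=10^{-3}\sigma_0|w|\ge v_0$ and
\begin{enumerate}
\item[(P1)] $\|\one\{|x-sw|\ge vt\}\phi\|\le C_nt^{-n}$ for all $n$ and all $t\ge s$;
\item[(P2)] $\supp\hat\phi\subset\{|\xi_a-w|\le v\}$;
\item[(P3)] $\supp\hat\phi\subset\{|\xi^a|\le v\}$ or $\supp\phi\subset\{|x^a|\le\ell\}$.
\end{enumerate}
The positive constants $v_0,\ell,C_n$ are independent of $s$.
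\end{defi}

\begin{thm}\label{thm-before}
{\rm(a)} Let $\psi$ be a solution of \eqref{eq} with Schwartz data of norm one, and let $\eta,\varepsilon>0$. For all large $s$,
\[
\big(1-\chi(x/\eta s)\big)\psi(s)=\sum_{j\le C\log s}\phi_j(s)+\mathsf r(s),\qquad\|\mathsf r\|_{\av}\le\varepsilon,
\]
where each $\phi_j(s)$ is a safe state or a pair state at time $s$.

{\rm(b)} Let $\varphi$ be an $L^2$ solution of \eqref{eq} with $\|\one\{|x|\ge\eta t\}\varphi\|_{\av}=0$ for every $\eta>0$. Then $\varphi(0)\in\HH_{pp}$. The corresponding statement holds for $U^a$ on $L^2(X^a)$.
\end{thm}

\subsection{The evolution after time $s$}

\begin{thm}\label{thm-after}
The wave operators of Theorem \ref{main} exist. Their ranges are orthogonal to one another and to $\HH_{pp}$. Let $\HH_{sc}$ be the sum of these ranges. If $\phi$ is a safe state or a pair state at time $s$, then
\[
\operatorname{dist}\big(U(0,s)\phi,\HH_{sc}\big)\le Cs^{-\delta},
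\]
where $C$ depends on $\phi$ only through the constants in Definition \ref{def}, those of tameness included.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi$ be a solution of norm one with $\varphi(0)\perp\HH_{sc}$. Put $\zeta=1-\chi(y/\eta)$, and let $\psi$ be as in Theorem \ref{thm-before}(a). By Theorem \ref{thm-after},
\[
|\la\varphi(s),\zeta\psi(s)\ra|\le Cs^{-\delta}\log s+\|\mathsf r(s)\| .
\]
Since $\varepsilon$ is arbitrary, $\|\la\varphi,\zeta\psi\ra\|_{\av}=0$. Letting $\psi(0)\to\varphi(0)$ in $L^2$, we find $\|\la\varphi,\zeta\varphi\ra\|_{\av}=0$ for every $\eta$. Theorem \ref{thm-before}(b) gives $\varphi(0)\in\HH_{pp}$.
\end{proof}

Theorem \ref{thm-key} is used in Sections \ref{sec3} and \ref{sec4}. Its proof, in Section \ref{sec5}, is independent of them.

\section{The proof of Theorem \ref{thm-before}}\label{sec3}

\subsection{A logarithmic virial estimate}
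Let $M$ be large in terms of $\sigma_0$. Let $r_1$ be the convolution of the convex function
\[
\tfrac12\max\big\{|x|^2,\ M^2,\ |x_a|^2+1\ (a\in\mathcal A)\big\}
\]
with a smooth radial probability density supported in $|x|\le\frac12$. For $\ell\ge1$ put $r(x)=\ell^2r_1(x/\ell)$ and $h=r-\frac12|x|^2$. Define a partition of unity by
\[
j_*=\chi(x/2M\ell),\qquad j_a=(1-j_*)\chi(x^a/2\ell),\qquad j_0=1-j_*-\sum_aj_a .
\]

By \eqref{jacobi}, two of the $|x^a|$ can be bounded only where $|x|$ is bounded. So the maximum equals $\max\{M^2,|x_a|^2+1\}$ when $|x^a|\le1$. It equals $|x_a|^2+\max\{|x^a|^2,1\}$ when $|x^a|\le5$ and $|x|\ge M$. This gives the following properties.
\begin{itemize}
\item The Hessian $r''$ is nonnegative. It is the identity on $\supp j_0$. On $\supp j_a$ it dominates the projection onto $X_a$.
\item Outside a ball, $h$ is a constant plus a sum of $C_c^\infty$ functions of the $x^a$. Hence $h''x$ and all derivatives of $h$ are bounded.
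\item $\nabla_{x^a}r=0$ for $|x^a|\le\ell/2$, and $\nabla r=x+O(\ell)$. Hence $|\nabla r\cdot\nabla V|+|\Delta^2r|\le C\ell^{-\mu}$.
\end{itemize}
On the phase spaces of $X$ and of $X_a$, put
\[
\mathsf b(q,\xi)=\frac{|\xi-q|}{1+|q|+|\xi-q|}.
\]

\begin{pro}\label{virial}
There is $C$ such that for every solution $\psi$ of \eqref{eq} of norm one, and all $\ell\ge1$ and $R\ge2$,
\begin{gather}
\|\mathsf b\,\T j_0\psi\|_{\av}+\sum_a\|\mathsf b\,\T_aj_a\psi\|_{\av}\le C\ell^{-\mu/2},\label{vir1}\\
\big\|\one\{|q|\le1,\ |\xi|\ge R\}\,\T\psi\big\|_{\av}\le CR^{-1/2}.\label{vir2}
\end{gather}
\end{pro}

\begin{proof}
The operators on the left are uniformly bounded, so we may take Schwartz data. Then $\psi(t)$ is tame by Theorem \ref{thm-key}(a). Error terms that decay in $t$ may depend on $\psi$ and $\ell$. Put
\[
G=\tfrac12(y\cdot p+p\cdot y)-\tfrac12|y|^2,\qquad Q=|p-y|^2-x\cdot\nabla V .
\]
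Then $\partial_tG+i[H,G]=Q/t$, and
\begin{equation}\label{Gcomm}
i[G,y]=y/t,\qquad i[G,p]=(y-p)/t,\qquad i[G,F(x)]=x\cdot\nabla F/t .
\end{equation}
Thus $e^{i\tau G}$ preserves tameness for $|\tau|\le2$. Moreover $t[G,Q]$ is a polynomial in $(y,p)$ plus a bounded function.

Let $\mathsf k$ be the convolution of $\la\lambda\ra^{-1/2}$ with a nonzero, nonnegative Schwartz function whose Fourier transform is supported in $[-1,1]$. Then $\mathsf k(\lambda)$ is comparable to $\la\lambda\ra^{-1/2}$, and $\hat{\mathsf k}\in L^1$. Put $f(\lambda)=\int_0^\lambda\mathsf k^2$ and $u=\mathsf k(G)\psi$. Write $\mathsf k^2(\lambda)=\int m(\tau)e^{i\tau\lambda}d\tau$, with $m\in L^1$ supported in $[-2,2]$. Duhamel's formula gives
\[
\frac d{dt}\la\psi,f(G)\psi\ra=\frac1t\int m(\tau)\int_0^1\big\la\psi,e^{i(1-\lambda)\tau G}Q\,e^{i\lambda\tau G}\psi\big\ra\,d\lambda\,d\tau
=\frac1t\la u,Qu\ra+O(t^{-2+}),
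\]
because moving $Q$ across an exponential costs $O(t^{-1+})$. In the same way, $(\partial_t+iH)u=O(t^{-1+})$ in $L^2$.

Let $B=\frac12(\nabla h\cdot p+p\cdot\nabla h)$. Then $i[H,B]=p\cdot h''p-\frac14\Delta^2h-\nabla h\cdot\nabla V$. Since $h''y=O(1/t)$, we obtain
\[
\frac d{dt}\Big(\la\psi,f(G)\psi\ra+\frac1t\la u,Bu\ra\Big)\ge\frac1t\Big(\big\la(p-y)u,\,r''(p-y)u\big\ra-C\ell^{-\mu}\Big)-O(t^{-2+}).
\]
Now $|f(\lambda)|\le C\log(2+|\lambda|)$ and $\|G\psi\|=O(t^{0+})$. By Jensen's inequality, $\la\psi,f(G)\psi\ra=o(\log t)$. Integrating with and without the term containing $B$, we find
\begin{equation}\label{vir3}
\|j_0(p-y)u\|_{\av}+\sum_a\|j_a(p_a-y_a)u\|_{\av}\le C\ell^{-\mu/2},\qquad\|(p-y)u\|_{\av}\le C .
\end{equation}

It remains to pass to phase space. The function $x\cdot\nabla j_0$ is bounded, and $|\nabla j_0|\le C/\ell$. By \eqref{Gcomm}, $j_0(p-y)u$ therefore differs from $\mathsf k(G)(p-y)j_0\psi$ by at most $C/\ell+O(t^{-1+})$ in norm. Let $\Gamma=q\cdot\xi-\frac12|q|^2$. For tame $g$, \eqref{T1} gives $\T Gg=\Gamma\T g+O(t^{-1/2+})$. Duhamel's formula extends this to $e^{i\tau G}$, and hence to $\mathsf k(G)$. Therefore
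\[
\T\,\mathsf k(G)(p-y)j_0\psi=\mathsf k(\Gamma)(\xi-q)\,\T j_0\psi+O(t^{-1/2+}).
\]
The same argument applies to $j_a$, $p_a-y_a$ and $\T_a$. In that case the vectors involved are supported in $|x^a|\le C\ell$, so the part of $G$ acting on $x^a$ contributes $O(t^{-1+})$. It also applies with $j_0$ replaced by $1$.

Finally, $\mathsf k(\Gamma)|\xi-q|\ge c\,\mathsf b$ everywhere, and $\mathsf k(\Gamma)|\xi-q|\ge c|\xi|^{1/2}$ when $|q|\le1$ and $|\xi|\ge2$. So \eqref{vir3} gives \eqref{vir1} and \eqref{vir2}.
\end{proof}

\subsection{Slow solutions}
We prove Theorem \ref{thm-before}(b). Solutions with data in $\HH_{pp}$ have precompact orbits, so they satisfy its hypothesis. We may therefore assume that $\varphi(0)\perp\HH_{pp}$ and $\|\varphi(0)\|=1$, and look for a contradiction. Write $f\sim0$ when $\|f\|_{\av}=0$.

Let $n(\xi)=\chi(\xi)|\xi|^2+1-\chi(\xi)$. For $|q|\le\eta\le1$ we have $n(\xi)\le C(\mathsf b+\eta)$. The hypothesis, Proposition \ref{virial} and \eqref{T2} then give
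\begin{equation}\label{slow}
\|n(p)j_0\varphi\|_{\av}+\|n(p_a)j_a\varphi\|_{\av}\le C\ell^{-\mu/2},\qquad\|(1-\chi(p/R))\varphi\|_{\av}\le CR^{-1/2}.
\end{equation}
The RAGE theorem for a unitary operator (see \cite{EV}) says that the Ces\`aro means of $\|\mathsf CU(1,0)^k\varphi(0)\|^2$ tend to zero for every compact $\mathsf C$. Apply it to $\mathsf C=\chi(x/\ell)\chi(p/R)U(\tau,0)$ and integrate over $\tau\in[0,1]$. With \eqref{slow}, this yields
\begin{equation}\label{rage}
\one\{|x|\le\ell\}\varphi\sim0\qquad\text{for every }\ell .
\end{equation}

By periodicity, $U(t+1,t)=U(t,0)U(1,0)U(0,t)$. So the spectral measure of $\varphi(t)$ for $U(t+1,t)$ is independent of $t$ and has no atoms. Hence, for fixed $\lambda$ with $|\lambda|=1$, and all $g$ and $\varepsilon>0$,
\begin{equation}\label{atom}
|\la\varphi(t),g\ra|\le o_\varepsilon(1)\|g\|+\varepsilon^{-1}\|(U(t+1,t)-\lambda)g\|,
\end{equation}
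where $o_\varepsilon(1)\to0$ as $\varepsilon\to0$, uniformly in $t$ and $g$.

Since $\|(e^{-i\tau p^2/2}-1)g\|\le C\|n(p)g\|$ for $|\tau|\le1$, Duhamel's formula gives
\[
\|(U(t+1,t)-1)g\|\le C\|n(p)g\|+\sup_\tau\|V(\tau)g\| .
\]
Take $g=j_0\varphi(t)$ and $\lambda=1$ in \eqref{atom}. By \eqref{slow},
\begin{equation}\label{j0}
\|\la\varphi,j_0\varphi\ra\|_{\av}\to0\qquad\text{as }\ell\to\infty .
\end{equation}

We turn to $j_a$. Put $\mathsf U=U^a(1,0)$. For $e\in L^2(X^a)$ let
\[
e_t=U^a(t-\lfloor t\rfloor,0)e,\qquad c_e(t)=\la e_t,\varphi(t)\ra_{L^2(X^a)}\in L^2(X_a).
\]
The vectors $e_t$ lie in a compact set. So \eqref{slow} and \eqref{rage}, with $\ell\to\infty$, give $n(p_a)c_e\sim0$, and $\one\{|x_a|\le\ell\}c_e\sim0$ for every $\ell$. Also, $I_a\to0$ as $|x_a|\to\infty$ with $x^a$ bounded. Comparing $U$ with the propagator of $H_a$ by Duhamel's formula, we get for each integer $m\ge1$
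\begin{equation}\label{shift}
U(t+m,t)\big(e_t\otimes c_e(t)\big)-(\mathsf U^me)_t\otimes c_e(t)\sim0 .
\end{equation}

If $e$ is an eigenvector of $\mathsf U$, take $g=e_t\otimes c_e(t)$ in \eqref{atom}. Since $\la\varphi(t),g\ra=\|c_e(t)\|^2$, \eqref{shift} gives $c_e\sim0$.

If $e\perp\HH^a_{pp}$, pair \eqref{shift} with $\varphi(t+m)$. This gives $\|c_e(t)\|^2\le\|c_{\mathsf U^me}(t+m)\|^2$ up to a term $\sim0$. A fixed time shift changes the logarithmic mean of a bounded function by $o(1)$. Averaging over $m=1,\dots,N$, we find
\[
\|c_e\|_{\av}^2\le\Big\|\frac1N\sum_{m=1}^N|\mathsf U^me\ra\la\mathsf U^me|\Big\|\le\Big(\frac1{N^2}\sum_{m,m'\le N}|\la e,\mathsf U^{m-m'}e\ra|^2\Big)^{1/2}.
\]
The right side tends to zero by Wiener's theorem. By linearity and density, $c_e\sim0$ for every $e$.

The operators $\chi(x^a/2\ell)\chi(p^a/R)U^a(\tau,0)$ on $L^2(X^a)$ are compact and norm continuous in $\tau\in[0,1]$. Approximating them by operators of finite rank, we get $\chi(x^a/2\ell)\chi(p^a/R)\varphi\sim0$. Let $R\to\infty$ and use \eqref{slow} to obtain $j_a\varphi\sim0$. Together with \eqref{rage} and \eqref{j0}, this contradicts $j_*+j_0+\sum j_a=1$.

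For $U^a$ on $L^2(X^a)$, use the convex function $\frac12\max\{|x^a|^2,M^2\}$ and omit the cut-offs $j_a$. Tameness follows from Theorem \ref{thm-key}(a) with $K=H_a$ and product data. The proofs of Proposition \ref{virial}, \eqref{rage} and \eqref{j0} are unchanged, and the last two already give the contradiction.

\subsection{Completion of the proof}
We prove (a). Put $\zeta=1-\chi(\cdot/\eta)$ and $\varepsilon_0=10^{-5}\sigma_0$. For fixed $\ell$ and large $s$, \eqref{T2} gives
\[
\zeta(y)\psi(s)=\T^*\zeta(q)\T j_0\psi+\sum_a\T_a^*\zeta(q)\T_aj_a\psi+O(s^{-1/2}).
\]
Put into $\mathsf r$ this error and the contributions of the points with $|z|>s$ or $|\xi-q|>\varepsilon_0|q|$. The first set contributes $O(s^{-\infty})$, by tameness. On the second set, $\mathsf b\ge c(\eta)>0$ wherever $\zeta(q)\ne0$. By \eqref{vir1} we can fix $\ell$ so that $\|\mathsf r\|_{\av}\le\varepsilon$.

Consider the remaining points in the term with $j_0$. Those with $|q^b|\ge2\varepsilon_0|q|$ for all $b$ are safe as soon as $\theta(s)\le\varepsilon_0\eta$. They contribute a safe state.

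Every other point has $|q^a|<2\varepsilon_0|q|$ for some $a$. Cover the annulus $\{\eta/2\le|q_a|\le s\}\subset X_a$ by $O(\log s)$ balls $B(w,\varepsilon_0|w|)$ centred in it. This divides the points into $O(\log s)$ cells, on each of which
\[
|q-w|\le v/10,\qquad|\xi-w|\le v/10,\qquad v=10^{-3}\sigma_0|w| .
\]
The contribution of a cell is tame and has norm at most one. Its Fourier transform is supported in $|\xi-w|\le v/10+s^{-1/2}$, which gives (P2) and (P3). Each of its packets has norm at most $C_n(vt/\sqrt s)^{-n}$ on $\{|x-sw|\ge vt\}$, and the cell has polynomially bounded volume. This gives (P1).

The term with $j_a$ is divided by the same balls. Its pieces are supported in $|x^a|\le4\ell$, and (P1) and (P2) follow as before. \qed

\section{The proof of Theorem \ref{thm-after}}\label{sec4}

\subsection{Propagation of packets}
For a potential $Y$, a solution of $i\partial_tu=(\frac12p^2+Y)u$ is called \emph{asymptotically free} if it is asymptotic to $D^Y(t)f$ for some $f$, where
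\[
D^Y(t)=\exp\Big(-i\int_1^t\big(\tfrac12p^2+Y(\tau,\tau p)\big)d\tau\Big).
\]
Such solutions form a closed subspace. The following lemma is standard; see \cite[Chapter 3]{DG}.

\begin{lem}\label{dollard}
Let $Y(t,x)$, $x\in\R^n$, be real and satisfy $|\partial_x^\alpha Y|\le C_\alpha t^{-\mu-|\alpha|}$. Then every solution is asymptotically free, and every $f\in L^2$ occurs. If $F$ is smooth and bounded with all its derivatives, then $F(y)D^Y(t)f$ is asymptotic to $D^Y(t)F(p)f$.
\end{lem}

\begin{proof}
The components of $A_\lambda=\lambda x+(1-\lambda)tp$ commute, and
\[
\partial_\lambda Y(t,A_\lambda)=\nabla Y(t,A_\lambda)\cdot(x-tp)+\tfrac{it}2\Delta Y(t,A_\lambda).
\]
Hence $\|(Y(t,x)-Y(t,tp))g\|\le Ct^{-1-\mu}(\|(x-tp)g\|+\|g\|)$. Along either evolution, with Schwartz data, $\|(x-tp)g(t)\|=O(t^{1-\mu})$. Since $2\mu>1$, Cook's method applies in both directions. The same identity for $F(A_\lambda/t)$ gives the last claim.
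\end{proof}

We can now construct $W_0$. Let $\hat f\in C_c^\infty$, with $|\xi^b|\ge4c>0$ on its support for all $b$. Such $f$ are dense. Put $Y=\sum_bV_b\,(1-\chi(x^b/ct))$. On $\supp\hat f$ we have $V(\tau,\tau\xi)=Y(\tau,\tau\xi)$, and the modifying phase has derivatives $O(t^{1-\mu})$. Non-stationary phase gives $(V-Y)D_0(t)f=O(t^{-\infty})$. With the estimate in the proof of Lemma \ref{dollard}, Cook's method shows that $W_0$ exists. Its range consists of the initial values of the asymptotically free solutions of \eqref{eq}.

\begin{lem}\label{packet}
Let $K$ be as in \eqref{K}. Let $g$ be a packet at time $T$ centred at $z=(q,\xi)$, and put $\theta=\theta(T)$ and $\mathbf x(\tau)=Tq+(\tau-T)\xi$. The following hold uniformly in $z$.

{\rm(a)} If $z$ is safe for every $b\in\mathcal B$, there is an asymptotically free solution $h$ of $i\partial_\tau h=Kh$ with
\[
\|h(T)-g\|+\sup_{\tau\ge T}\big\|\one\{|x-\mathbf x(\tau)|\ge\theta\tau/2\}h(\tau)\big\|=O(T^{-\infty}).
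\]

{\rm(b)} Let $\mathcal B=\{a\}$ and $|q^a|\ge4\theta$, and suppose that $z$ is not outgoing for $a$. Then for $1\le s\le T$ and every solution $u$ of norm at most one,
\[
|\la g,u(T)\ra|\le C\big\|\one\{|x^a|\ge T|q^a|/4\}u(s)\big\|+O(T^{-\infty}).
\]
\end{lem}

\begin{proof}
Let $\mathcal V$ be the potential of $K$. Put $\tau_*=\max(\tau,T)$ and
\[
Y=E+\sum_{b\in\mathcal B}V_b\,\big(1-\chi(8x^b/\theta\tau_*)\big).
\]
Then $Y=\mathcal V$ where $|x^b|\ge\theta\tau_*/4$ for all $b\in\mathcal B$, and
\[
|\partial^\alpha Y|\le C_\alpha\big((\theta\tau_*)^{-\mu-|\alpha|}+\tau^{-\mu-|\alpha|}\big).
\]
Let $g(\tau)$ solve the equation with potential $Y$ and $g(T)=g$. The operators
\[
P=p-\xi,\qquad Z=x-\mathbf x(\tau)-\tau P
\]
commute with $i\partial_\tau-\frac12p^2$. Define
\[
m=\theta^{-1-\mu}T^{-\mu}=\theta T^{-\kappa},\qquad d_Z=m\sqrt{T\tau_*},\qquad d_P=m\tau_*/\tau .
\]
We have $m\ge T^{-1/2}$, $\theta d_Z\ge1$ and $1/d_P\le\tau/d_Z$. Neither $d_Z$ nor $d_P$ decreases as $\tau$ moves away from $T$. We claim that
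\begin{equation}\label{mom}
\|Z^\alpha P^\beta g(\tau)\|\le C_{\alpha\beta}\,d_Z^{|\alpha|}d_P^{|\beta|}\qquad(\tau\ge1).
\end{equation}

This holds at $\tau=T$ because $m\ge T^{-1/2}$. In a commutator with $Y$, $Z$ acts as $i\tau\nabla$ and $P$ as $-i\nabla$. Divide $[Z^\alpha P^\beta,Y]$ by $d_Z^{|\alpha|}d_P^{|\beta|}$. The result is a sum of lower order monomials in $Z/d_Z$ and $P/d_P$, with coefficients bounded by a multiple of
\[
\frac\tau{d_Z}\big((\theta\tau_*)^{-1-\mu}+\tau^{-1-\mu}\big).
\]
Since $\frac12<\mu<1$, the integral of this function over $[1,\infty)$ is at most $Cm^{-1}\theta^{-1-\mu}T^{-\mu}=C$. So \eqref{mom} follows by induction on $|\alpha|+|\beta|$.

(b) For $\tau\le T$, \eqref{mom} gives $\|(x-\mathbf x(\tau))^\alpha g(\tau)\|\le C_\alpha(mT)^{|\alpha|}$. As $m=\theta T^{-\kappa}$, $g(\tau)$ is $O(T^{-\infty})$ outside the ball $|x-\mathbf x(\tau)|\le\theta T/2$. By \eqref{dich}, on this ball $|x^a|\ge T|q^a|/4\ge\theta T$, and so $Y=\mathcal V$ there. Duhamel's formula gives $\la g,u(T)\ra=\la g(s),u(s)\ra+O(T^{-\infty})$, which proves (b).

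(a) For $\tau\ge T$ put $\tilde g=\chi(8P/\theta)g(\tau)$. Its Fourier transform, as a function of $\xi'$, has the form
\[
e^{-i\tau|\xi'|^2/2-iT(q-\xi)\cdot\xi'}\,\mathsf g(\xi'),\qquad\supp\mathsf g\subset\{|\xi'-\xi|\le\theta/4\},
\]
and $\|\partial^\alpha\mathsf g\|\le C_\alpha d_Z^{|\alpha|}$ by \eqref{mom}. For $|x-\mathbf x(\tau)|\ge\theta\tau/2$, each integration by parts in the inversion formula gains a factor $Cd_Z/|x-\mathbf x(\tau)|$. Since $d_Z/\theta\tau\le\tau^{-\kappa}$,
\begin{equation}\label{loc}
\big\|\one\{|x-\mathbf x(\tau)|\ge\theta\tau/2\}\tilde g(\tau)\big\|=O(\tau^{-\infty}).
\end{equation}
Safety means that $|\mathbf x^b(\tau)|\ge\theta\tau$ for $\tau\ge T$. So $(\mathcal V-Y)\tilde g=O(\tau^{-\infty})$.

Next, $\|[\chi(8P/\theta),Y]g\|\le C\theta^{-2-\mu}\tau^{-1-\mu}$. This commutator term is also $O(T^{-\infty})$, because \eqref{mom} gives $\|P^\beta g\|+\|P^\beta Yg\|\le C_\beta m^{|\beta|}$. The minimum of the two bounds has integral $O(T^{-\infty})$ over $[T,\infty)$.

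Thus $(i\partial_\tau-K)\tilde g$ has norm $O(T^{-\infty})$ in $L^1([T,\infty);L^2)$. By Cook's method there is a solution $h$ asymptotic to $\tilde g$, with $\sup_{\tau\ge T}\|h-\tilde g\|=O(T^{-\infty})$. Also $\tilde g(T)=g+O(T^{-\infty})$.

By Lemma \ref{dollard}, $\tilde g$ is asymptotic to $D^Y(\tau)\chi(8P/\theta)f$ for some $f$. On the support of this cut-off, $|\xi'^b|\ge3\theta/4$ for $b\in\mathcal B$. Hence $Y(\tau,\tau\xi')=\mathcal V(\tau,\tau\xi')$ there for $\tau\ge T$, and $h$ is asymptotically free for $K$.
\end{proof}

\subsection{One pair in a decaying field}\label{sec-pair}
Let $E$ be as in \eqref{K}, extended by zero for $t<1$. Define $D_0^E$ and $D_a^E$ like $D_0$ and $D_a$, with $I_a$ replaced by $E$.

\begin{pro}\label{onepair}
Every solution of $i\partial_tu=(H_a+E)u$ is asymptotic to $D_0^E(t)f_0+D_a^E(t)f_a$ for some $f_0\in\HH_0$ and $f_a\in\HH_a$. Conversely, for every $f_a\in\HH_a$ some solution is asymptotic to $D_a^E(t)f_a$.
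\end{pro}

\begin{proof}
Put $K_1=H_a+E(t,x)$ and $K_2=H_a+E(t,x_a)$. Both have the form \eqref{K}. Let $\varphi$ be a solution of norm one of one of the two equations, orthogonal to all its asymptotically free solutions.

\emph{Step I. The pair has size $O(t^{1-\gamma})$.} By \eqref{dich}, outgoing points with $|q^a|\ge4\theta$ are safe for $a$. By Lemma \ref{packet}(a),
\begin{equation}\label{nonrad}
\la g,\varphi(t)\ra=O(t^{-\infty})\quad\text{for every packet $g$ centred at such a point}.
\end{equation}
Consider now the points with $|z|>t$, together with the points with $|q^a|\ge4\theta$ that are not outgoing. For a solution with $C_c^\infty$ data at time $1$, the norm of the transform over this set tends to zero, by tameness and Lemma \ref{packet}(b). By density the same holds for $\varphi$. Hence $\|\one\{|q^a|\ge4\theta\}\T\varphi\|\to0$. Since $\theta\sqrt t\to\infty$, \eqref{T2} gives
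\begin{equation}\label{size}
\big\|\one\{|x^a|\ge8t^{1-\gamma}\}\varphi(t)\big\|\to0 .
\end{equation}

\emph{Step II. $\varphi$ is asymptotic to a solution of the other equation.} Let $\varepsilon>0$. Choose a Schwartz solution $\psi$ of the same equation as $\varphi$, with $\|\psi\|=1$ and $\|\psi-\varphi\|\le\varepsilon$. For large $s$, let $u$ solve the other equation with $u(s)=\chi(x^a/8s^{1-\gamma})\psi(s)$. Then $u(t)$ is tame for $t\ge s$.

Put $J=\chi(x^a/100t^{1-\gamma})$. Since $\|J(K_1-K_2)\|\le Ct^{-\gamma-\mu}$,
\[
\frac d{dt}\la\varphi,Ju\ra=(t/2\pi)^d\int\T u(z)\,\la\varphi,(\mathbf D_0J)g_z\ra\,dz+O(t^{-\gamma-\mu}).
\]
We show that the integral is $O(t^{-\infty})$, uniformly in $s$. The region $|z|>t$ is negligible by tameness. For $|z|\le t$ there are three cases.
\begin{itemize}
\item If $|q^a|\le80\theta$, then $(\mathbf D_0J)g_z=O(t^{-\infty})$, because the coefficients of $\mathbf D_0J$ are supported in $|x^a|\ge100\theta t$.
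\item If $|q^a|>80\theta$ and $z$ is not outgoing, then $\T u(z)=O(t^{-\infty})$. This follows from Lemma \ref{packet}(b), since $u(s)$ is supported in $|x^a|\le16s^{1-\gamma}$.
\item If $|q^a|>80\theta$ and $z$ is outgoing, \eqref{nonrad} applies, because $\la z\ra^{-1}(\mathbf D_0J)g_z$ is a packet centred at $z$.
\end{itemize}
Since $\gamma+\mu>1$, integration and \eqref{size} give
\[
\sup_{t\ge s}|\la\varphi(t),u(t)\ra-1|\le\varepsilon+o(1)\qquad(s\to\infty).
\]
As $\|u\|\le1$, we have $\sup_{t\ge s}\|\varphi(t)-u(t)\|\le2\sqrt\varepsilon$ for large $s$. The Cauchy criterion proves the claim.

\emph{Step III. Conclusion.} The propagator of $K_2$ is the tensor product of $U^a$ and a propagator on $L^2(X_a)$ to which Lemma \ref{dollard} applies. So, up to $o(1)$, the solutions for $K_2$ are exactly the functions $D_a^E(t)f$ with $f\in L^2(X)$.

A solution for $K_1$ is the sum of an asymptotically free solution and one orthogonal to all such. By Steps I and II, the latter is asymptotic to some $D_a^E(t)f$, and
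\[
\big\|\one\{|x^a|\ge8t^{1-\gamma}\}(U^a(t,0)\otimes1)f\big\|\to0 .
\]
Pair $f$ with arbitrary vectors of $L^2(X_a)$ and apply Theorem \ref{thm-before}(b) for $U^a$. This gives $f\in\HH_a$.

Conversely, let $f\in\HH_a$. Then $\sup_t\|\one\{|x^a|\ge\ell\}D_a^E(t)f\|\to0$ as $\ell\to\infty$. On the other hand, asymptotically free solutions leave every set $\{|x^a|\le\ell\}$, by non-stationary phase. So the solution for $K_2$ asymptotic to $D_a^E(t)f$ is orthogonal to the asymptotically free ones. Step II finishes the proof.
\end{proof}

\subsection{The emitted wave misses the third particle}
Let $\phi$ be a pair state at time $s$, with $a,w,v$ as in Definition \ref{def}. Put
\begin{equation}\label{EJ}
E=I_a\,\chi\Big(\frac{y-w}{32v}\Big),\qquad J_1=\chi\Big(\frac{y-w}{16v}\Big),\qquad J_2=\chi\Big(\frac{p_a-w}{v}\Big).
\end{equation}
On $\supp E$ we have $|x^a|\le|w|t$, and $|x^b|\ge\sigma_0|w|t/2$ for $b\ne a$. Hence $|\partial^\alpha E|\le C_\alpha(|w|t)^{-\mu-|\alpha|}$, and $E$ satisfies the hypotheses of Theorem \ref{thm-key}(b) uniformly in $w$. Let $u$ solve
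\[
i\partial_tu=(H_a+E)u,\qquad u(s)=\phi .
\]
Let $\Pi$ be the orthogonal projection onto $(\Ran W_0)^\perp$.

\begin{pro}\label{miss}
For all $t\ge s$, the difference $\mathsf d(t)=U(t,s)\phi-J_1J_2u(t)$ satisfies
\[
\|\Pi\,U(0,t)\mathsf d(t)\|+\|\one\{|x^a|\le vt\}\mathsf d(t)\|\le Cs^{-\delta}.
\]
\end{pro}

\begin{proof}
We may assume that $s$ is large, so that $\theta(t)$ is much smaller than $v_0$. By (P1) and (P2), $\mathsf d(s)=O(s^{-\infty})$. Since $E=I_a$ on $\supp J_1$ and $\|[E,J_2]\|\le Ct^{-1-\mu}$,
\begin{equation}\label{source}
(\partial_t+iH)\mathsf d=-(\mathbf D_0J_1)J_2u+O(t^{-1-\mu}).
\end{equation}
By tameness, \eqref{T1} and \eqref{T2},
\begin{equation}\label{symb}
t\,\T(\mathbf D_0J_1)J_2u=\mathsf a\,\T u+O(t^{-1/2+}).
\end{equation}
Here the function $\mathsf a(z)$ is bounded by $C\la z\ra$ and supported in
\[
S=\{16v\le|q-w|\le32v,\quad|\xi_a-w|\le2v\}.
\]
Call $z\in S$ \emph{good} if $|z|\le t$, $|q^a|\ge8v$, $z$ is outgoing for $a$, and $z$ is safe for all pairs. We shall prove that
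\begin{equation}\label{bad}
\big\|\one\{z\in S,\ z\text{ not good}\}\,\T u(t)\big\|\le Ct^{-2\delta}.
\end{equation}
The points with $|z|>t$ are negligible by tameness, and we discard them.

\emph{Step I. The external variables.} Let $F=1-\chi(\cdot/3v)$ and fix $t$. The operator $F((x_a-\tau p_a)/t)$ commutes with $i\partial_\tau-H_a$. Writing $\chi$ as a Fourier integral, we see that its commutator with $E(\tau)$ has norm at most $C\tau^{-\mu}/t$. Hence
\[
\|F(y_a-p_a)u(t)\|\le\|F(\mathsf X-\mathsf P)\phi\|+Ct^{-\mu},\qquad\mathsf X=\frac{x_a-sw}t,\quad\mathsf P=\frac{s(p_a-w)}t .
\]
Let $F_1$ be a cut-off at scale $v$, equal to $1$ on $B(0,v)$ and supported in $B(0,3v/2)$. By (P1) and (P2), $\phi=F_1(\mathsf X)F_1(\mathsf P)\phi+O(t^{-\infty})$. The three symbols in $F(\mathsf X-\mathsf P)F_1(\mathsf X)F_1(\mathsf P)$ have product zero, and $[\mathsf X_j,\mathsf P_k]=i\delta_{jk}s/t^2$. So this operator has norm $O(1/t)$.

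By \eqref{T2}, the points with $|q_a-\xi_a|\ge6v$ contribute $O(t^{-1/2})$ to \eqref{bad}. The remaining points of $S$ satisfy
\[
|q_a-w|\le8v,\qquad8v\le|q^a|\le32v .
\]

\emph{Step II. Points that are not outgoing.} These contribute $O(t^{-\infty})$, by Lemma \ref{packet}(b) and (P1). The remaining points are safe for $a$ by \eqref{dich}, and they satisfy $|\xi^a|\ge4v$. By \eqref{T2}, on them we may replace $u$ by
\[
u_1=\big(1-\chi(p^a/2v)\big)u,
\]
with an error $O(t^{-1/2})$. It remains to estimate $\T u_1$ on the set
\[
\mathcal N=\big\{|q^a|\le32v,\ |q_a-w|\le8v,\ |\xi_a-w|\le2v,\ z\text{ is not safe for some }b\ne a\big\}.
\]

\emph{Step III. $\mathcal N$ is thin in angle.} Choose a two-dimensional plane in $\R^d$ that contains $w$. This is where $d\ge2$ is needed. Let $R_\vartheta$ be the rotation by $\vartheta$ in this plane. It acts on $z$ by rotating $q^a$ and $\xi^a$, and it fixes $q_a$ and $\xi_a$. We claim that for every $z$,
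\begin{equation}\label{thin}
\big|\{\vartheta\in[0,2\pi]:R_\vartheta z\in\mathcal N\}\big|\le C\theta .
\end{equation}
We may assume that $z$ satisfies the three inequalities in the definition of $\mathcal N$, since they are rotation invariant. Fix $b\ne a$. For $\lambda\in[0,1]$ put
\[
\mathbf u(\lambda)=c_{ab}\big((1-\lambda)q^a+\lambda\xi^a\big),\qquad\mathbf w(\lambda)=-\sigma_{ab}\big((1-\lambda)q_a+\lambda\xi_a\big).
\]
Then $|\mathbf u(0)|\le32v$ and $|\mathbf w'|\le10v$. The projection of $\mathbf w(\lambda)$ on the plane has length at least $990v$.

If $R_\vartheta z$ is not safe for $b$, then $|R_\vartheta\mathbf u(\lambda)-\mathbf w(\lambda)|\le\theta$ for some $\lambda$. This $\lambda$ belongs to the set
\[
\mathcal I=\big\{\lambda:\ \big||\mathbf u(\lambda)|-|\mathbf w(\lambda)|\big|\le\theta\big\},
\]
which does not depend on $\vartheta$. Suppose that $\mathcal I$ is not empty, and let $\lambda_0=\min\mathcal I$. Then $|\mathbf u(\lambda_0)|\ge989v$. Since $\mathbf u$ is affine and $|\mathbf u(0)|\le32v$, it follows that $|\mathbf u'|\ge957v$ and $\partial_\lambda|\mathbf u|\ge\frac12|\mathbf u'|$ at $\lambda_0$. By convexity the last inequality persists for $\lambda\ge\lambda_0$. So $\partial_\lambda(|\mathbf u|-|\mathbf w|)\ge\frac14|\mathbf u'|$ there, and $\mathcal I$ has diameter at most $8\theta/|\mathbf u'|$.

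Consequently every $\vartheta$ in question satisfies $|R_\vartheta\mathbf u(\lambda_0)-\mathbf w(\lambda_0)|\le17\theta$. If there is such a $\vartheta$, then $R_\vartheta\mathbf u(\lambda_0)$ runs over a circle of radius at least $900v$. This proves \eqref{thin}.

\emph{Step IV. Angular averaging.} Let $L$ be the generator of $R_\vartheta$ on $L^2(X)$. Since the window $\omega$ is radial, $\T$ intertwines $e^{i\vartheta L}$ with the rotation of $z$. By \eqref{thin} and Fubini's theorem,
\[
\int_0^{2\pi}\big\|\one_{\mathcal N}\T e^{i\vartheta L}g\big\|^2d\vartheta\le C\theta\|g\|^2\qquad(g\in L^2).
\]
Apply this to $g=u_1$ and to $g=Lu_1$. Then use $\|F(0)\|^2\le C\|F\|_{L^2}\|F\|_{H^1}$ for the Hilbert space valued function $F(\vartheta)=\one_{\mathcal N}\T e^{i\vartheta L}u_1$. By (P3) and Theorem \ref{thm-key}(b),
\[
\|\one_{\mathcal N}\T u_1\|^2\le C\theta\,(1+\|Lu_1\|)=O(t^{1-\mu-\gamma+})=O(t^{-5\delta+}).
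\]
This proves \eqref{bad}.

\emph{Step V. Integration in time.} By tameness, the points with $|z|\ge t^\delta$ contribute $O(t^{-\infty})$ to $\mathsf a\T u$. So \eqref{source}, \eqref{symb} and \eqref{bad} give
\[
\mathsf d(t)=-\int_s^tU(t,\tau)\,\T^*\big(\one_{\rm good}\,\mathsf a\,\T u\big)(\tau)\,\frac{d\tau}\tau+O(s^{-\delta}).
\]
Let $z$ be good at time $\tau$. By \eqref{dich}, its straight line satisfies $|\mathbf x^a(t)|\ge4vt$ for $t\ge\tau$. Lemma \ref{packet}(a), applied to $H$, gives
\[
\|\Pi\,U(0,\tau)g_z\|+\sup_{t\ge\tau}\|\one\{|x^a|\le vt\}U(t,\tau)g_z\|=O(\tau^{-\infty}).
\]
The good set has polynomially bounded volume, and the proposition follows.
\end{proof}

\subsection{Completion of the proof}
\emph{Existence of $W_a$.} By linearity and density it is enough to treat $f=e\otimes c$ of the following form. The vector $e$ is a unit eigenvector of $U^a(1,0)$, with eigenvalue $\lambda$. The vector $c$ has norm one, and $\hat c\in C_c^\infty(B(w,v/2))$ for some $w\ne0$, with $v=10^{-3}\sigma_0|w|$.

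Define $E,J_1,J_2$ by \eqref{EJ}, and put $\Phi(t)=D_a(t)f$. On $\supp\hat c$, the dynamics $D_a$ and $D_a^E$ differ by a phase that is independent of $t\ge1$. By Proposition \ref{onepair}, some solution for $H_a+E$ is asymptotic to $\Phi$. By Lemma \ref{dollard}, $\one\{|x^a|\le vt\}J_1J_2\Phi$ is also asymptotic to $\Phi$.

For integer $s$ we have $\Phi(s)=\lambda^se\otimes c(s)$, where $c(s)$ is the modified free evolution of $c$. Choose a unit vector $e'\in C_c^\infty$ with $\|e-e'\|\le\varepsilon$, and put $\phi=\lambda^se'\otimes c(s)$. This is a pair state at time $s$; (P1) follows by non-stationary phase. The corresponding $u$ satisfies $\sup_{t\ge s}\|u(t)-\Phi(t)\|\le\varepsilon+o(1)$ as $s\to\infty$. Proposition \ref{miss} gives
\[
\sup_{t\ge s}\big\|\one\{|x^a|\le vt\}U(t,s)\phi-\Phi(t)\big\|\le\varepsilon+o(1).
\]
Both $U(t,s)\phi$ and $\Phi(t)$ are unit vectors. So $\sup_{t\ge s}\|U(t,s)\phi-\Phi(t)\|\le C\sqrt\varepsilon$ for large $s$, and $U(0,t)\Phi(t)$ is Cauchy.

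\emph{Orthogonality.} Up to errors that vanish as $\ell\to\infty$, uniformly in $t$, solutions with data in $\HH_{pp}$ stay in $\{|x|\le\ell\}$, and $D_a(t)f_a$ stays in $\{|x^a|\le\ell\}$. As $t\to\infty$, $D_a(t)f_a$ leaves every bounded set, and $D_0(t)f_0$ leaves every set $\{|x^a|\le\ell\}$. For $a\ne b$, the set $\{|x^a|\le\ell,\ |x^b|\le\ell\}$ is bounded. These facts give all the orthogonality relations.

\emph{The distance estimate.} For a safe state it follows from Lemma \ref{packet}(a), with the bound $O(s^{-\infty})$.

Let $\phi$ be a pair state. By Proposition \ref{onepair}, $u$ is asymptotic to $D_0^Ef_0+D_a^Ef_a$. By Lemma \ref{dollard}, and since $x^a$ stays tight in the second term, $J_1J_2u$ is asymptotic to
\[
D_0^E(t)\,\mathsf j(p)f_0+D_a^E(t)\,\mathsf j(p_a)f_a,\qquad\mathsf j(\xi)=\chi\Big(\frac{\xi-w}{16v}\Big)\chi\Big(\frac{\xi_a-w}v\Big).
\]
On $\supp\mathsf j$ we have $E(\tau,\tau\xi)=I_a(\tau,\tau\xi)$ for $\tau\ge1$. So the last expression equals $D_0(t)f_0'+D_a(t)f_a'$ for some $f_0'\in\HH_0$ and $f_a'\in\HH_a$. Letting $t\to\infty$ in Proposition \ref{miss}, we obtain
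\[
\big\|\Pi\big(U(0,s)\phi-W_af_a'\big)\big\|\le Cs^{-\delta}.
\]
This proves Theorem \ref{thm-after}. \qed

\section{The proof of Theorem \ref{thm-key}}\label{sec5}

\subsection{Two lemmas}
The first lemma is a form of local smoothing which holds for an arbitrary real potential.

\begin{lem}\label{flux}
Let $c>0$ and $\frac12<\nu<1$. There is a bounded real function $\Phi$ on $\R$, with Fourier transform supported in $[-c,c]$, such that the following holds. Let $\mathcal V$ be real and bounded, and let
\[
i\partial_tg=(\tfrac12p^2+\mathcal V)g+F\qquad\text{on }[s,T].
\]
Suppose that $\supp\hat g(t)\subset\{e\cdot\xi\ge c\}$ for a fixed unit vector $e$. Then
\[
\sup_{[s,T]}\|g\|^2+\int_s^T\|\la e\cdot x\ra^{-\nu}g\|^2dt\le C\|g(s)\|^2+C\int_s^T\big(|\la g,F\ra|+|\la\Phi(e\cdot x)g,F\ra|\big)dt,
\]
where $C$ depends only on $c$ and $\nu$.
\end{lem}

\begin{proof}
Let $\varpi$ be the convolution of $\la\cdot\ra^{-\nu}$ with a nonzero, nonnegative Schwartz function whose Fourier transform is supported in $[-c/2,c/2]$. Then $\varpi$ is comparable to $\la\cdot\ra^{-\nu}$. Let $\Phi$ be a primitive of $\varpi^2$, and evaluate both functions at $e\cdot x$. We have $i[\frac12p^2+\mathcal V,\Phi]=\varpi\,(e\cdot p)\,\varpi$. The Fourier transform of $\varpi g$ is supported in $\{e\cdot\xi\ge c/2\}$. Hence
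\[
\frac d{dt}\la g,\Phi g\ra\ge\frac c2\|\varpi g\|^2-2|\la\Phi g,F\ra| .
\]
Integrate this, and use $\big|\frac d{dt}\|g\|^2\big|\le2|\la g,F\ra|$.
\end{proof}

\begin{lem}\label{comm}
Let $0\le\nu\le1$ and $|\nabla Y|\le A\la x^b\ra^{-2\nu}$. Then
\[
\big\|\la x^b\ra^\nu[\zeta(p),Y]\la x^b\ra^\nu\big\|\le CA\int\la h\ra^2\,|(\nabla\zeta)^\vee(h)|\,dh .
\]
If $\zeta$ depends only on $\xi^b$, the integral is taken over $X^b$, and only $\nabla_{x^b}Y$ is needed.
\end{lem}

\begin{proof}
Up to a constant factor, the kernel of the commutator is $(\nabla\zeta)^\vee(h)\cdot\int_0^1\nabla Y(x-\lambda h)\,d\lambda$, with $h=x-x'$. The last integral is at most $CA\la h\ra^{2\nu}\la x^b\ra^{-\nu}\la x'^b\ra^{-\nu}$. Apply Young's inequality.
\end{proof}

\subsection{Completion of the proof}

\emph{Step I. High frequencies.} Let $T\ge s$, $\nu=(1+\mu)/2$ and $M_n=\|\phi\|_{H^{n/2}}^2+T\|\phi\|^2$. We prove by induction on $n$ that, for $R\ge1$,
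\begin{align}
\sup_{[s,T]}\|\zeta(p/R)u\|^2&\le C_{n,\zeta}R^{-n}M_n&&\text{for all }\zeta\in C_c^\infty(X\setminus\{0\}),\label{An}\\
\int_s^T\|\la x^b\ra^{-\nu}\zeta(p/R)u\|^2dt&\le C_{n,\zeta}R^{-n}M_n&&\text{for all $b$ and all }\zeta\in C_c^\infty(X\setminus X_b).\label{Bn}
\end{align}
Both are trivial for $n=0$, and for bounded $R$. Assume them for $n$, and let $R$ be large.

Call $\zeta$ \emph{flat} if $\supp\nabla_{\xi^b}\zeta$ is disjoint from $X_b$ for every $b$. Each $\xi_0\ne0$ has flat cut-offs of arbitrarily small support that equal $1$ near $\xi_0$. Indeed, take $\chi((\xi-\xi_0)/\varepsilon)$ if $\xi_0$ lies in no $X_b$. Take $\chi((\xi_b-\xi_0)/\varepsilon)\chi(\xi^b/\varepsilon)$ if $\xi_0\in X_b$; by \eqref{jacobi} there is at most one such $b$.

The operators $\zeta(p/R)$ are uniformly bounded on the weighted spaces in \eqref{Bn}. By a partition of unity, it is therefore enough to treat flat $\zeta$ of small support. We may also assume that $e\cdot\xi\ge c>0$ on $\supp\zeta$ for some unit vector $e$, with $e\in X^b$ in the case of \eqref{Bn}.

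Apply Lemma \ref{flux}, with the constant $1$ in place of $c$, to $g=\zeta(p/R)u$. The source is
\[
F=\sum_{b\in\mathcal B}[\zeta(p/R),V_b]u+[\zeta(p/R),E]u .
\]
Let $V_b'$ and $E'$ be obtained from $V_b$ and $E$ by multiplying their Fourier transforms by $\chi(\cdot/\sqrt R)$. The differences are $O(R^{-\infty})$ in $L^\infty$, so they contribute at most $CR^{-n-1}T\|\phi\|^2$. Below, $\Phi$ stands for $1$ or for $\Phi(e\cdot x)$.

The Fourier kernel of $[\zeta(p/R),V_b']$ vanishes unless both frequencies lie within $2\sqrt R$ of $R\supp\nabla_{\xi^b}\zeta$. Multiplication by $\Phi$ shifts frequencies by at most $1$. Choose $\tilde\zeta\in C_c^\infty(X\setminus X_b)$ equal to $1$ near $\supp\nabla_{\xi^b}\zeta$. Then
\[
\big\la\Phi g,[\zeta(p/R),V_b']u\big\ra=\big\la\Phi\,(\tilde\zeta\zeta)(p/R)u,\ [\zeta(p/R),V_b']\,\tilde\zeta(p/R)u\big\ra .
\]
Since $|\nabla V_b'|\le C\la x^b\ra^{-2\nu}$, Lemma \ref{comm} and \eqref{Bn} bound the time integral of its modulus by $CR^{-n-1}M_n$.

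Similarly, $[\zeta(p/R),E']$ has norm at most $CR^{-1}t^{-1-\mu}$, and it only sees frequencies near $R\supp\zeta$. By \eqref{An}, it contributes at most $CR^{-n-1}M_n$. Finally, $\|g(s)\|^2\le CR^{-n-1}M_{n+1}$. This closes the induction.

\emph{Step II. Proof of {\rm(a)}.} Sum \eqref{An}, with $n=2k+2$, over dyadic $R$. This gives
\[
\|u(t)\|_{H^k}\le C_k\big(\|\phi\|_{H^{k+1}}+t^{1/2}\big)\le C_kt\qquad\text{for every }k .
\]
Interpolation with $\|u\|\le1$ yields $\|u(t)\|_{H^k}=O(t^{0+})$ for every $k$. Next,
\[
\frac d{dt}\|\la x\ra^ku\|\le C\|\la x\ra^{k-1}\nabla u\|\le C\|\la x\ra^ku\|^{1-1/k}\|u\|_{H^k}^{1/k}.
\]
The last inequality follows from a dyadic decomposition in $x$, Sobolev interpolation and H\"older's inequality. Integrating, we get $\|\la x\ra^ku(t)\|^{1/k}=O(t^{1+})$. The mixed norms in the definition of tameness are bounded by $C(\|\la x/t\ra^ku\|+\|u\|_{H^k})$ for large $k$. This proves (a).

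\emph{Step III. Proof of {\rm(b)}.} In this step $x,p,\xi$ stand for $x^a,p^a,\xi^a$. Fix $\epsilon\in(0,\frac1{100})$ and an integer $k_0$. Let $T\ge s$ be large; for bounded $T$ the claim follows from (a). Put
\[
\lambda=T^\epsilon,\qquad\Lambda=T^{1-\mu+3\epsilon},\qquad\rho=\la x\ra^{-(1+\epsilon)/2}.
\]
Let $\mathcal V_0=V_a+E$ and $\mathcal V_{j+1}=[L,\mathcal V_j]$. These are functions with $|\partial_x^\alpha\mathcal V_j|\le C\la x\ra^{-\mu-|\alpha|}$, uniformly in $t$ and $x_a$. The vectors $u_k=L^ku$ satisfy
\[
i\partial_tu_k=Ku_k+\sum_{j=1}^k\binom kj\mathcal V_ju_{k-j}.
\]

Write $\mathcal V_j=\mathcal V_j^\flat+\mathcal V_j^\sharp$, where $\mathcal V_j^\flat$ is obtained by multiplying the Fourier transform in $x$ by $\chi(\lambda\xi)$. Then
\begin{equation}\label{split}
|\mathcal V_j^\flat|\le C\la x\ra^{-\mu},\qquad|\nabla_x\mathcal V_j^\flat|\le C(\lambda+|x|)^{-1-\mu},\qquad|\mathcal V_j^\sharp|\le C_n\la x/\lambda\ra^{-n}.
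\end{equation}
The first two bounds use $1+\mu<d$. The third follows from Taylor's formula, since all moments of $\check\chi$ of positive order vanish.

Choose smooth radial functions $Z_0=1-\chi(\cdot/2),Z_1,Z_2,\dots$. Each of them vanishes near the closed unit ball, and $Z_{n+1}=1$ near $\supp Z_n$. Put $\zeta_n=Z_n(p/v)$ and
\[
N_n=\sum_{k=0}^{k_0}\Lambda^{-k}\Big(\sup_{[s,T]}\|\zeta_nu_k\|+\|\rho\,\zeta_nu_k\|_{L^2([s,T];L^2)}\Big).
\]
By (a), $N_n\le C_nT^{k_0+1}$. We claim that
\begin{equation}\label{rec}
N_n\le C_n\big(T+T^{-\epsilon/2}N_{n+1}\big).
\end{equation}

Write $\zeta_n$ as a finite sum of multipliers $\zeta(p)$, each supported in $\supp Z_n(\cdot/v)$ and in a cone $\{e\cdot\xi\ge|\xi|/2\}$. Uniformly for $v\ge v_0$, these are symbols of order zero. So they are bounded on every space $L^2(\la x\ra^mdx)$, and the integral in Lemma \ref{comm} is bounded. Apply Lemma \ref{flux} to $g=\zeta(p)u_k$, with $c=v_0/2$ and $\nu=(1+\epsilon)/2$. By the Cauchy--Schwarz inequality,
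\[
\sup\|g\|+\|\rho g\|_{L^2L^2}\le C\|g(s)\|+C\|\rho^{-1}F\|_{L^2L^2},\qquad F=[\zeta,\mathcal V_0]u_k+\sum_{j=1}^k\binom kj\zeta\mathcal V_ju_{k-j}.
\]
We estimate the right side term by term.

\emph{The data.} If $\supp\hat\phi\subset\{|\xi|\le v\}$, then $g(s)=0$. If $\supp\phi\subset\{|x|\le\ell\}$, then $\|g(s)\|\le C\|\phi\|_{H^k}\le CT$.

\emph{The terms with $\mathcal V_j^\sharp$.} We have $\|\la x\ra^{-k}u_{k-j}\|\le C\|u\|_{H^k}$. By \eqref{split} and (a), these terms contribute at most $CT^{1/2}\lambda^{k+1}T^\epsilon\le CT\Lambda^k$.

\emph{The terms with $\mathcal V_j^\flat$.} Multiplication by $\mathcal V_j^\flat$ shifts $\xi$ by at most $2/\lambda$. So for large $T$ we may replace $u_{k-j}$ by $\zeta_{n+1}u_{k-j}$ in these terms. By \eqref{split} and Lemma \ref{comm},
\[
\big\|\rho^{-1}[\zeta,\mathcal V_0^\flat]\rho^{-1}\big\|\le C\lambda^{\epsilon-\mu}\le CT^{-\epsilon/2}.
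\]
For $j\ge1$, the region $|x|\ge T^{1+\epsilon}$ is negligible by (a). Hence
\begin{align*}
\|\rho^{-1}\zeta\mathcal V_j^\flat\zeta_{n+1}u_{k-j}\|&\le C\big\|\la x\ra^{1+\epsilon-\mu}\rho\,\zeta_{n+1}u_{k-j}\big\|\\
&\le CT^{-\epsilon}\Lambda\,\|\rho\,\zeta_{n+1}u_{k-j}\|+O(T^{-\infty}).
\end{align*}
Dividing by $\Lambda^k$ and summing over $k$ and over the pieces $\zeta$, we obtain \eqref{rec}.

After a number of iterations depending only on $k_0$ and $\epsilon$, \eqref{rec} gives $N_0\le CT$. Since $L$ commutes with $\zeta_0$, this means $\|L^{k_0}\zeta_0u(T)\|\le CT\Lambda^{k_0}$. By the spectral theorem for $L$,
\[
\|L\zeta_0u(T)\|\le\|\zeta_0u(T)\|^{1-1/k_0}\,\|L^{k_0}\zeta_0u(T)\|^{1/k_0}\le CT^{1-\mu+3\epsilon+1/k_0}.
\]
As $\epsilon$ and $k_0$ are arbitrary, (b) follows. \qed

\end{document}
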